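\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\supp}{supp}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Lin}{\mathcal{L}}

\begin{document}

\title{Primarity of Bochner--Lebesgue spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  Let $X$ be a Banach space and $1\le p<\infty$. We ask when $L^p(X)$ is primary. Call $X$ \emph{homogeneous} if a compact metrizable group acts
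  on it by isometries so that convolution with every continuous function is compact. Up to renorming, this class contains $L^1$, $C[0,1]$, the
  separable rearrangement invariant spaces on $[0,1]$ and all spaces with an unconditional finite dimensional decomposition.

  Our main result extends the Enflo--Maurey theorem to this class. For every bounded operator $T$ on $L^p(X)$ there are contractions $A,B$ with
  $AB=\Id$ such that
  \[
    ATB=\text{a pointwise multiplier}+\text{a compact operator of small norm}.
  \]
  Consequently, $L^p(X)$ is primary whenever $X$ is homogeneous and has the primary factorization property. For spaces $X$ with an unconditional
  basis we obtain a necessary and sufficient condition for $L^p(X)$ to be primary. It shows that $L^p(X)$ is primary whenever $X$ is. For $p=1$,
  homogeneity may be replaced by separability and the absence of a complemented copy of $\ell^1$.
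\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $T$ be a bounded linear operator on the Bochner--Lebesgue space $L^p(X)$, and let $P_E$ denote multiplication by the indicator of a set
$E\subset[0,1)$. Every partition of the unit interval represents $T$ by a matrix with entries $P_FTP_E$. When $X$ is separable and all these
matrices are diagonal, $T$ acts pointwise,
\[
  (Tf)(s)=M(s)f(s),\qquad M(s)\in\Lin(X).
\]
Questions about such an operator can be answered in $X$, one point at a time. We show that, for a large class of spaces $X$, the problem of
factoring the identity through an arbitrary operator on $L^p(X)$ reduces to this case.

A Banach space $Z$ is \emph{primary} if in every decomposition $Z=Z_1\oplus Z_2$ one of the summands is isomorphic to $Z$. The problem of deciding
which classical spaces are primary goes back to Lindenstrauss~\cite{lindenstrauss}. For Bochner--Lebesgue spaces it has been treated one family at
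a time. The known cases include $L^p$, due to Enflo and Maurey~\cite{maurey}; the reflexive spaces $L^p(L^q)$ and the spaces $L^p(E)$, where $E$
has a symmetric basis, due to Capon~\cite{capon82,capon83}; and $L^1(L^p)$, due to Lechner, Motakis, M\"uller and Schlumprecht~\cite{lmms22}.

In~\cite{lmms23} the same four authors turned to $L^p(L^1)$, $L^1(H^1)$ and $H^1(L^1)$. They solved the factorization problem for Haar
multipliers, and asked which of the mixed Lebesgue--Hardy spaces are primary. The case $L^p(L^1)$ was recently settled by A.~Acuaviva and
P.~Acuaviva~\cite{aa}.

We prove a permanence theorem which derives the primarity of all the spaces just named from the corresponding one-parameter facts. It uses neither
the Haar system in $X$ nor any assumption of reflexivity or UMD. The closest general results concern discrete sums: under suitable hypotheses,
Acuaviva~\cite{acuaviva} transfers the uniform primary factorization property from $X$ to $\ell^1(X)$, $c_0(X)$ and $\ell^\infty(X)$. See
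also~\cite{ak}.

\subsection{Concepts, methods and techniques}
Since $L^p(X)$ is isomorphic to its $\ell^p$-sum, Pe{\l}czy\'nski's decomposition method~\cite{pelczynski} reduces its primarity to the following
task. Given an operator $T$, factor the identity through $T$ or through $\Id-T$. We recall the two approaches to this task on which we build.

\subsubsection{\bf The Enflo--Maurey theorem~\cite{maurey}}
For an operator $T$ on $L^p$ the argument has two steps.

\smallskip\noindent\textbf{Step 1.}
A weak limit along rapidly oscillating signs produces a bounded function, the diagonal of $T$. Compressed to a suitable sub-$\sigma$-algebra, $T$
is close to a multiplication operator.

\smallskip\noindent\textbf{Step 2.}
On a set of positive measure, either the multiplier $m$ or $1-m$ is bounded away from zero. Restricting to this set gives the factorization.

\subsubsection{\bf Capon's projection~\cite{capon83,lmms23}}
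Suppose now that $X$ has a basis $(e_n)$. A sign can be chosen to oscillate rapidly relative to finitely many vectors $e_n$, but not relative to
all of them. Hence a tensor product construction controls $T$ on the vectors $h_I\otimes e_n$ only when the frequency of $h_I$ is large compared
with $n$. On the remaining vectors a second, possibly different, limit appears. The triangular projection which separates the two regions is
Capon's projection. In~\cite{capon83,lmms23} the two limits are shown to agree when this projection is unbounded.

\subsubsection{\bf The present paper}
We use an embedding for which the second region is empty. If $(e_n)$ is $1$-unconditional, the embedding is
\[
  h_I\otimes e_n\longmapsto \rho_n\tilde h_I\otimes e_n ,
\]
where $(\tilde h_I)$ is a faithful Haar system and $\rho_n$ is a sign which oscillates rapidly relative to $n$. It is an isometry, and each basis
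vector now carries a high frequency in the outer variable. In general, the signs are replaced by a group $G$ acting on $X$ through a
representation $\pi$.

\smallskip\noindent\textbf{Step 1.}
We subtract the diagonal from $T$, and show that the remainder sees only the mean of a function which oscillates along a random partition.
Variance estimates for random signs are used for a related purpose in~\cite{lmms22,lmms23}.

\smallskip\noindent\textbf{Step 2.}
We construct a function $u\colon[0,1)\to G$ as an infinite product of small oscillating factors, and we twist the Enflo--Maurey embedding by
$\pi(u(s))$. Twisting a vector-valued function by a representation is a standard device in transference~\cite{cw}. The point here is that the mean
of each factor is a compact operator. Thus finitely many conditions at each stage suffice to control the remainder in norm.

\smallskip\noindent\textbf{Step 3.}
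The resulting multiplier need not be close to a scalar. We factor the identity in each fibre and assemble the factorizations by measurable
selection.

\smallskip
For $p=1$ we give a second argument, which needs no group. It adapts Kalton's~\cite{kalton} analysis of operators on $L^1$.

\subsection{Organization of the paper}
Section~\ref{sec:main} contains the statements, the examples and some open problems. Random partitions are treated in Section~\ref{sec:random},
and the reduction to pointwise multipliers in Section~\ref{sec:reduction}. In Section~\ref{sec:factor} we deduce the results on primarity.
Section~\ref{sec:one} concerns the case $p=1$.

\section{Main results}\label{sec:main}

\subsection{Reduction to pointwise multipliers}

\begin{ntn}
  All Banach spaces are real, $1\le p<\infty$, and $1/p+1/p'=1$.
  \begin{enumerate}[label=(\alph*)]
  \item $\D_n$ is the set of dyadic intervals of length $2^{-n}$ in $[0,1)$, and $\D=\bigcup_n\D_n$. The halves of $I\in\D$ are $I^+$ and $I^-$.
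    A \emph{dyadic set} is a finite union of dyadic intervals. A \emph{step function} is a function which, for some $n$, is constant on each
    $I\in\D_n$. We write $\E_n$ for the conditional expectation with respect to $\D_n$.
  \item $L^p(X)=L^p([0,1);X)$. For $f\in L^p(X)$ and a bounded, strongly measurable function $g$ with values in $X^*$ we put
    $\langle g,f\rangle=\int_0^1\langle g(s),f(s)\rangle\,ds$. An operator on $X$ or $X^*$ acts pointwise on functions, and we keep the same
    symbol for this action.
  \item A \emph{pointwise multiplier} on $L^p(X)$ is an operator $(Mf)(s)=M(s)f(s)$, whose symbol $M\colon[0,1)\to\Lin(X)$ is bounded and
    strongly Borel. The latter means that $s\mapsto M(s)x$ is Borel for every $x\in X$.
  \end{enumerate}
\end{ntn}

\begin{dfn}
  An operator $S$ \emph{factors through} $T$ if $S=ATB$ for some bounded operators $A,B$. A Banach space $Z$ has the \emph{primary factorization
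    property} if, for each $T\in\Lin(Z)$, the identity of $Z$ factors through $T$ or through $\Id-T$.
\end{dfn}

If $Z$ has this property and $Z\simeq\ell^p(Z)$, then $Z$ is primary~\cite{pelczynski,lp}. This applies to $Z=L^p(X)$.

\begin{dfn}
  A Banach space $X$ is \emph{homogeneous} if there are a compact metrizable group $G$ and a strongly continuous representation $\pi$ of $G$ by
  isometries of $X$ such that the operator
  \[
    \pi(\varphi)x=\int_G\varphi(\gamma)\pi(\gamma)x\,d\gamma
  \]
  is compact for every $\varphi\in C(G)$. Here $d\gamma$ is the normalized Haar measure.
\end{dfn}

The identity of a homogeneous space is the strong limit of a sequence of operators $\pi(\varphi)$. Hence such a space is separable.

\begin{rem}\label{rem:examples}
  It suffices to check compactness on a set of functions with dense linear span in $C(G)$. On the Cantor group $\Delta=\{\pm1\}^{\N}$ we may use
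  the Walsh functions. This gives the following examples.
  \begin{enumerate}[label=(\alph*)]
  \item A space with a $1$-unconditional finite dimensional decomposition is homogeneous, with $\Delta$ acting by changes of signs.
  \item A Haar system space, that is, the completion of the scalar step functions under a rearrangement invariant norm, is homogeneous, with
    $\Delta$ acting by dyadic translations. So is its subspace of functions with mean zero. This includes $L^1$ and $C(\Delta)$.
  \item The Schatten classes $S^q$, $1\le q<\infty$, and the space of compact operators on $\ell^2$ are homogeneous, with $\Delta\times\Delta$
    changing the signs of rows and columns.
  \item If $X$ is homogeneous under $G$, then $L^p(X)$ is homogeneous under $\Delta\times G$, where $\Delta$ translates the outer variable.
  \end{enumerate}
\end{rem}

The following is our main theorem.

\begin{thm}\label{thm:reduction}
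  Let $X$ be homogeneous, $T\in\Lin(L^p(X))$ and $\eta>0$. There are operators $A,B$ on $L^p(X)$ with $\|A\|,\|B\|\le1$ and $AB=\Id$, a pointwise
  multiplier $M$, and a compact operator $W$ with $\|W\|<\eta$, such that
  \[
    ATB=M+W .
  \]
\end{thm}

\subsection{Primarity}
By Theorem~\ref{thm:reduction} we only need to consider multipliers. Moreover, it is enough to factor the identity of $X$ through them.

\begin{thm}\label{thm:pfp}
  For a homogeneous space $X$ the following are equivalent.
  \begin{enumerate}[label=(\roman*)]
  \item $L^p(X)$ has the primary factorization property.
  \item For every pointwise multiplier $M$ on $L^p(X)$, the identity of $X$ factors through $M$ or through $\Id-M$.
  \end{enumerate}
  Both conditions hold if $X$ has the primary factorization property. In that case $L^p(X)$ is primary for all $1\le p<\infty$.
\end{thm}

If $X$ has an unconditional basis $(e_n)$, the members of $L^p(X)$ are scalar functions on $[0,1)\times\N$. For a Borel set
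$\Lambda\subset[0,1)\times\N$, let $Z_\Lambda$ be the band of those functions which vanish outside $\Lambda$. For $N\subset\N$, let $X_N$ be the
closed span of $(e_n)_{n\in N}$. In this setting primarity can be tested on bands alone.

\begin{thm}\label{thm:unconditional}
  For a Banach space $X$ with an unconditional basis the following are equivalent.
  \begin{enumerate}[label=(\roman*)]
  \item $L^p(X)$ is primary.
  \item $L^p(X)$ has the primary factorization property.
  \item For every Borel set $\Lambda\subset[0,1)\times\N$, either $Z_\Lambda$ or $Z_{\Lambda^c}$ contains a complemented copy of $X$.
  \end{enumerate}
  These conditions hold if, for every $N\subset\N$, either $X_N$ or $X_{N^c}$ contains a complemented copy of $X$. In particular, if $X$ is
  primary, then $L^p(X)$ is primary for all $1\le p<\infty$.
\end{thm}

The next theorem requires no symmetry and no approximation property.

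\begin{thm}\label{thm:one}
  Let $X$ be a separable Banach space with the primary factorization property which contains no complemented copy of $\ell^1$. Then $L^1(X)$ has
  the primary factorization property and is primary.
\end{thm}

\begin{cor}\label{cor:examples}
  Let $X$ be one of the following spaces:
  \begin{enumerate}[label=(\alph*)]
  \item a primary space with an unconditional basis, or a space with a subsymmetric basis;
  \item $L^q$ with $1\le q<\infty$, or $C(K)$ with $K$ an uncountable compact metric space;
  \item a one-parameter Haar system Hardy space in the sense of~\cite{ls} in which the Rademacher sequence is weakly null, for instance $H^1$.
  \end{enumerate}
  Then $L^{p_1}(L^{p_2}(\cdots L^{p_k}(X)\cdots))$ is primary for all $k\ge1$ and $1\le p_1,\dots,p_k<\infty$. Moreover, $L^1(J)$ is primary,
  where $J$ is the James space.
\end{cor}

\begin{proof}
  The spaces in (c) are the closed spans of the Haar system under a rearrangement invariant norm or under the associated square function norm. By
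  Remark~\ref{rem:examples} and Milutin's theorem, each space in (a)--(c) is therefore isomorphic to a homogeneous space.

  In case (a), Theorem~\ref{thm:unconditional} shows that $L^{p_k}(X)$ has the primary factorization property. In the other cases $X$ itself has
  this property, by~\cite{maurey} for $L^q$, by~\cite{lp} for $C(K)$, and by~\cite{ls} for (c). Hence Theorem~\ref{thm:pfp} gives the same
  conclusion. Now iterate, using Theorem~\ref{thm:pfp} and Remark~\ref{rem:examples}(d).

  The space $J$ does not contain $\ell^1$, and its identity factors through every operator on $J$ which is not weakly compact~\cite{laustsen}.
  Thus Theorem~\ref{thm:one} applies.
\end{proof}

\begin{rem}
  In~\cite{lmms23} the outer Lebesgue space consists of functions with mean zero. The corresponding space $L^p_0(X)$ is complemented in $L^p(X)$.
  It also contains a complemented copy of $L^p(X)$, formed by the functions which are odd about $1/2$. So the two spaces are isomorphic, by the
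  decomposition method. The space $H^1(L^1)$ of~\cite{lmms23} is $L^1_0(H^1)$ with the variables exchanged. Corollary~\ref{cor:examples}
  therefore shows that the spaces $L^p(L^q)$ and $L^p(H^q)$, $1\le p,q<\infty$, and $H^1(L^1)$ of that paper are all primary.
\end{rem}

\subsection{Conclusions and open problems}
Our results do not cover arbitrary spaces $X$. Nor do they cover general bi-parameter Hardy spaces with a square function in the outer variable,
since multiplication by a sign is in general unbounded there. We leave the following questions open.

\begin{question}
  Let $X$ be separable and have the primary factorization property. Is $L^p(X)$ primary? For $p=1$, can the assumption concerning $\ell^1$ be
  removed from Theorem~\ref{thm:one}?
\end{question}

\begin{question}
  Let $X$ be homogeneous and primary. Is $L^p(X)$ primary?
\end{question}

\section{The diagonal of an operator and random partitions}\label{sec:random}

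In this section $X$ is any Banach space, and $T\in\Lin(L^p(X))$ satisfies $\|T\|\le1$. Fix a non-principal ultrafilter $\mathcal U$ on $\N$. For
step functions $f$ with values in $X$ and $g$ with values in $X^*$, define the bilinear forms
\[
  D(f,g)=\lim_{N\to\mathcal U}\sum_{I\in\D_N}\langle\chi_Ig,T(\chi_If)\rangle,
  \qquad
  R(f,g)=\langle g,Tf\rangle-D(f,g).
\]
If $f$ and $g$ are constant on $I$, then $|\langle\chi_Ig,T(\chi_If)\rangle|\le|I|\,\|f(I)\|\,\|g(I)\|$. Hence
\begin{equation}\label{eq:local}
  |D(f,g)|\le\int_0^1\|f(s)\|\,\|g(s)\|\,ds
  \qquad\text{and}\qquad
  |R(f,g)|\le2\|f\|_p\|g\|_{p'} .
\end{equation}
In particular, $D(f,g)=0$ when $f$ and $g$ have disjoint supports. We do not need $D$ to be represented by an operator on $L^p(X)$.

\begin{lem}\label{lem:partition}
  Let $\mathcal F$ and $\mathcal G$ be finite sets of step functions with values in $X$ and $X^*$, respectively. Let $q$ be a power of two,
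  $n\in\N$ and $\varepsilon>0$. There is a partition $E_1,\dots,E_q$ of $[0,1)$ into dyadic sets such that
  \begin{enumerate}[label=(\roman*)]
  \item $|E_i\cap I|=|I|/q$ for all $i$ and all $I\in\D_n$;
  \item $|R(\chi_{E_i}f,\chi_{E_j}g)-q^{-2}R(f,g)|<\varepsilon$ for all $i,j$ and all $f\in\mathcal F$, $g\in\mathcal G$.
  \end{enumerate}
\end{lem}

\begin{proof}
  Fix $f\in\mathcal F$ and $g\in\mathcal G$. For scalar step functions $\alpha,\beta$ put $r(\alpha,\beta)=R(\alpha f,\beta g)$.

  \smallskip\noindent\textsf{Step 1.}
  We claim that there are a constant $C$ and a nondecreasing function $\omega$, with $\omega(\delta)\to0$ as $\delta\to0$, such that
  \begin{equation}\label{eq:modulus}
    |r(\alpha,\beta)|\le\min\bigl\{C,\ \omega(|\supp\alpha|),\ \omega(|\supp\beta|)\bigr\}
    \qquad\text{whenever }|\alpha|,|\beta|\le1 .
  \end{equation}
  For the contribution of $D$ this follows from~\eqref{eq:local}. The contribution of $T$ equals $\int\beta\,\tau\alpha$, where
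  \[
    (\tau\alpha)(s)=\langle g(s),T(\alpha f)(s)\rangle
  \]
  defines a bounded operator $\tau\colon L^p\to L^1$. Since $p<\infty$, this contribution is small when $\supp\alpha$ is small. The unit ball of
  $L^\infty$ is relatively weakly compact in $L^p$, so its image under $\tau$ is uniformly integrable. Thus the contribution is also small when
  $\supp\beta$ is small. This proves~\eqref{eq:modulus}.

  Next, \eqref{eq:local} gives $\sum_{I\in\D_N}D(\chi_If,\chi_Ig)=D(f,g)$. By the definition of $D$,
  \begin{equation}\label{eq:trace}
    \lim_{N\to\mathcal U}\sum_{I\in\D_N}r(\chi_I,\chi_I)=0 .
  \end{equation}

  \smallskip\noindent\textsf{Step 2.}
  Give the intervals in $\D_N$ independent labels, uniformly distributed in $\{1,\dots,q\}$. Let $E_i$ be the union of the intervals with label
  $i$. The random variable $Y=r(\chi_{E_i},\chi_{E_j})$ has expectation
  \[
    q^{-2}R(f,g)+(\delta_{ij}q^{-1}-q^{-2})\sum_{I\in\D_N}r(\chi_I,\chi_I).
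  \]
  Changing the label of one interval $I$ changes $Y$ by at most
  \[
    a_I=|r(\chi_I,\chi_{E_j})|+|r(\chi_{E_i},\chi_I)|+|r(\chi_I,\chi_I)| .
  \]
  By~\eqref{eq:modulus} we have $a_I\le3\omega(2^{-N})$ and $\sum_Ia_I\le3C$. For the first two terms of $a_I$, the bound on the sum follows by
  choosing signs. For the third term, it follows by averaging $r(\sum_I\theta_I\chi_I,\sum_I\theta_I\epsilon_I\chi_I)$ over all signs $\theta_I$,
  where $\epsilon_I$ is the sign of $r(\chi_I,\chi_I)$.

  The Efron--Stein inequality~\cite{steele} states that $\operatorname{Var}Y\le\frac12\sum_I\E(Y-Y_I)^2$, where $Y_I$ is obtained by resampling
  the label of $I$. Hence $\operatorname{Var}Y\le5C\omega(2^{-N})$. Together with~\eqref{eq:trace}, this shows that $Y\to q^{-2}R(f,g)$ in
  probability as $N\to\mathcal U$. By the law of large numbers we also have $|E_i\cap I|\to|I|/q$ in probability, for each $I\in\D_n$.

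  \smallskip\noindent\textsf{Step 3.}
  There are only finitely many $f,g,i,j$ and $I\in\D_n$. We may therefore choose $N$, with $q$ dividing $2^{N-n}$, and a labelling for which all
  these quantities are as close to their limits as we wish. Relabelling intervals of arbitrarily small total measure $\delta$ then makes (i)
  exact. By~\eqref{eq:modulus} this changes each $Y$ by at most $2\omega(\delta)$, so (ii) holds as well.
\end{proof}

\section{Twisted faithful systems and the reduction theorem}\label{sec:reduction}

\subsection{Basic operators}
A \emph{faithful system} is a family $(\Gamma_I)_{I\in\D}$ of Borel sets such that $\Gamma_{[0,1)}=[0,1)$, $|\Gamma_I|=|I|$, and $\Gamma_I$ is
the disjoint union of $\Gamma_{I^+}$ and $\Gamma_{I^-}$. Let $\Sigma$ be the $\sigma$-algebra which it generates. The formula
$H(\chi_I\otimes x)=\chi_{\Gamma_I}\otimes x$ defines an isometry $H$ of $L^p(X)$ onto the subspace of $\Sigma$-measurable functions. If $\Pi$ is
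a pointwise multiplier which is a surjective isometry, then
\begin{equation}\label{eq:AB}
  B=\Pi H
  \qquad\text{and}\qquad
  A=H^{-1}\,\E(\,\cdot\mid\Sigma)\,\Pi^{-1}
\end{equation}
are contractions with $AB=\Id$. We shall recognize multipliers by the following standard fact.

\begin{lem}\label{lem:multiplier}
  Let $X$ be separable. If $M\in\Lin(L^p(X))$ satisfies $P_{I'}MP_I=0$ for all disjoint $I,I'\in\D$, then $M$ is a pointwise multiplier.
\end{lem}

\begin{proof}
  The operator $M$ commutes with every $P_I$. For $s\in I\in\D_n$ put
  \[
    M_n(s)x=\frac1{|I|}\int_IM(1\otimes x)=\frac1{|I|}\int_IM(\chi_I\otimes x).
  \]
  H\"older's inequality gives $\|M_n(s)\|\le\|M\|$. For each $x$, the martingale $M_n(\cdot)x$ converges almost everywhere to $M(1\otimes x)$. By
  separability, $M_n(s)$ converges strongly for all $s$ outside a Borel null set. The limit, extended by zero, is the symbol of a multiplier
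  which agrees with $M$ on step functions.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:reduction}}
Write $Z=L^p(X)$ and assume, as we may, that $\|T\|\le1$. Put $\eta_m=2^{-m}\eta/6$.

\smallskip\noindent\textsf{Step 1. Compact means.}
Replace $G$ by $G\times\{\pm1\}$, acting by $\pm\pi(\gamma)$. We may then assume that $\int_G\pi(\gamma)\,d\gamma=0$. Fix a compatible
bi-invariant metric on $G$.

Put $\varphi_1=1$. For $m\ge2$, choose successively continuous probability densities $\varphi_m$, supported within distance $2^{-m}$ of the unit
element, so that $\|\varphi_m*\varphi_{m+1}-\varphi_m\|_1\le\eta_m$ for all $m\ge1$. Define
\[
  K_m=\int_G\varphi_m(\gamma)\pi(\gamma)\,d\gamma,\qquad
  \check K_m=\int_G\varphi_m(\gamma)\pi(\gamma^{-1})\,d\gamma,\qquad
  L_m=\check K_m^* .
\]
These are compact contractions, $K_1=0$, and
\begin{equation}\label{eq:absorb}
  \|K_mK_{m+1}-K_m\|\le\eta_m,\qquad\|L_mL_{m+1}-L_m\|\le\eta_m .
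\end{equation}

Let $\pi'(\gamma)=\pi(\gamma^{-1})^*$ be the dual representation. Let $X'$ be the closed subspace of those $x^*\in X^*$ for which
$\gamma\mapsto\pi'(\gamma)x^*$ is norm continuous. Since $\varphi_m$ is uniformly continuous, $L_m$ maps $X^*$ into $X'$. For $x^*\in X'$ we have
$L_mx^*=\int\varphi_m(\gamma)\pi'(\gamma)x^*\,d\gamma$ as a Bochner integral, and $L_mx^*\to x^*$. Both $K_m$ and $\check K_m$ tend strongly to
$\Id_X$. In particular, $X'$ separates the points of $X$.

\smallskip\noindent\textsf{Step 2. The inductive statement.}
At stage $m\ge0$ we shall have dyadic sets $(\Gamma_I)_{I\in\D_m}$, forming level $m$ of a faithful system, and a step function
$u_m\colon[0,1)\to G$. We start with $\Gamma_{[0,1)}=[0,1)$ and with $u_0$ equal to the unit element.

For $\D_m$-measurable functions $f$ and $g$, with values in $X$ and $X^*$, put
\[
  (B_mf)(s)=\pi(u_m(s))f(I),\qquad(B_m'g)(s)=\pi'(u_m(s))g(I),\qquad s\in\Gamma_I,\ I\in\D_m,
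\]
and $\Phi_m(f,g)=R(B_mf,B_m'g)$. For any $f\in Z$ and any $X^*$-valued step function $g$, put
\[
  \Psi_m(f,g)=\Phi_m(K_{m+1}\E_mf,\ L_{m+1}\E_mg).
\]
By~\eqref{eq:local}, both forms are bounded by $2\|f\|_p\|g\|_{p'}$, whatever the choices made. Also $\Psi_0=0$, because $K_1=0$.

For $m\ge1$ consider the sets
\[
  \mathcal F_m=\{K_{m+1}\E_mf:\|f\|_p\le1\},\qquad\mathcal G_m=\{L_{m+1}\E_mg:\|g\|_{p'}\le1\}.
\]
They are relatively compact, they do not depend on the construction, and the members of $\mathcal G_m$ take values in $X'$. We shall pass from
stage $m-1$ to stage $m$ in such a way that $u_{m-1}^{-1}u_m$ takes values in $\supp\varphi_m$ and
\begin{equation}\label{eq:induction}
  |\Phi_m(f,g)-\Psi_{m-1}(f,g)|\le\eta_m,\qquad f\in\mathcal F_m,\ g\in\mathcal G_m .
\end{equation}

\smallskip\noindent\textsf{Step 3. The inductive step.}
By compactness and the uniform bound on the forms, it suffices to obtain~\eqref{eq:induction}, with $\eta_m/2$ in place of $\eta_m$, for $f$ and
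$g$ in given finite subsets of $\mathcal F_m$ and $\mathcal G_m$.

Let $k$ be a power of two and $\gamma_1,\dots,\gamma_k\in\supp\varphi_m$. Put $q=2k$. For each of the $q$ indices $i=(l,\pm)$, where
$1\le l\le k$, define $\D_{m-1}$-measurable functions by
\[
  f_i(I)=\pi(\gamma_l)f(I^\pm),\qquad g_i(I)=\pi'(\gamma_l)g(I^\pm),\qquad I\in\D_{m-1}.
\]
Their averages are
\[
  \bar f=\frac1q\sum_if_i=\frac1k\sum_{l=1}^k\pi(\gamma_l)\E_{m-1}f,\qquad
  \bar g=\frac1q\sum_ig_i=\frac1k\sum_{l=1}^k\pi'(\gamma_l)\E_{m-1}g .
\]
Only finitely many vectors of $X$ and $X'$ are involved. By the law of large numbers for samples with density $\varphi_m$, we can choose $k$ and
the $\gamma_l$ so that $\bar f$ and $\bar g$ are as close as we wish to $K_m\E_{m-1}f$ and $L_m\E_{m-1}g$. We choose them so that
\begin{equation}\label{eq:sample}
  |\Phi_{m-1}(\bar f,\bar g)-\Psi_{m-1}(f,g)|\le\eta_m/4
\end{equation}
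for all $f,g$ under consideration.

Take $n$ so large that each $\Gamma_I$, $I\in\D_{m-1}$, is a union of intervals in $\D_n$. Apply Lemma~\ref{lem:partition} to the step functions
$B_{m-1}f_i$ and $B_{m-1}'g_j$, with $\varepsilon=\eta_m/(4q^2)$. With the resulting partition $(E_{l,\pm})$, put
\[
  \Gamma_{I^\pm}=\Gamma_I\cap\bigcup_{l=1}^kE_{l,\pm},\qquad
  u_m(s)=u_{m-1}(s)\gamma_l\quad\text{for }s\in E_{l,+}\cup E_{l,-}.
\]
Part (i) of the lemma gives $|\Gamma_{I^\pm}|=|I|/2$. Moreover,
\[
  B_mf=\sum_i\chi_{E_i}B_{m-1}f_i,\qquad B_m'g=\sum_j\chi_{E_j}B_{m-1}'g_j .
\]
Summing part (ii) over $i$ and $j$, we get $|\Phi_m(f,g)-\Phi_{m-1}(\bar f,\bar g)|\le\eta_m/4$. Together with~\eqref{eq:sample}, this completes
the inductive step.

\smallskip\noindent\textsf{Step 4. The compact operator.}
Let $\|f\|_p,\|g\|_{p'}\le1$. By~\eqref{eq:induction}, the number $\Psi_m(f,g)$ is within $\eta_m$ of
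\[
  \Phi_{m-1}(K_mK_{m+1}\E_{m-1}f,\ L_mL_{m+1}\E_{m-1}g).
\]
By~\eqref{eq:absorb}, the latter is within $4\eta_m$ of $\Psi_{m-1}(f,g)$. Therefore, for all $f$ and $g$,
\begin{equation}\label{eq:cauchy}
  |\Psi_m(f,g)-\Psi_{m-1}(f,g)|\le5\eta_m\|f\|_p\|g\|_{p'} .
\end{equation}

Each $\Psi_m$ is represented by an operator on $Z$. Indeed, for $f\in Z$ and $I\in\D_m$ define $\ell_I\in X^{**}$ by
\[
  \ell_I(x^*)=|I|^{-1}\Phi_m(K_{m+1}\E_mf,\ \chi_I\otimes x^*).
\]
Since $\check K_{m+1}$ is compact, $\check K_{m+1}^{**}\ell_I$ belongs to $X$. Thus
\[
  W_mf=\sum_{I\in\D_m}\chi_I\otimes\check K_{m+1}^{**}\ell_I
\]
belongs to $Z$, and $\langle g,W_mf\rangle=\Psi_m(f,g)$.

The $X^*$-valued step functions norm $Z$. Hence $\|W_mf\|\le2\|K_{m+1}\E_mf\|$, which shows that $W_m$ is compact. Since $W_0=0$, it follows
from~\eqref{eq:cauchy} that $(W_m)$ converges in norm to a compact operator $W$ with $\|W\|\le5\sum_{m\ge1}\eta_m<\eta$.

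\smallskip\noindent\textsf{Step 5. The multiplier.}
The functions $u_m$ converge uniformly to a Borel function $u\colon[0,1)\to G$. Let $\Pi$ be the multiplier with symbol $\pi(u(s))$, and define
$A,B$ by~\eqref{eq:AB}.

Let $f$ be an $X$-valued step function and $g$ an $X'$-valued step function. Put $(B'g)(s)=\pi'(u(s))(Hg)(s)$, where $H$ is defined on
$X'$-valued step functions by the same formula as before. Then $\langle g,Ah\rangle=\langle B'g,h\rangle$ for all $h\in Z$. For large $m$ the
functions
\[
  f^{(m)}=B_mK_{m+1}f,\qquad g^{(m)}=B_m'L_{m+1}g
\]
are defined. As $f$ and $g$ take finitely many values, these functions converge uniformly to $Bf$ and $B'g$.

Suppose that $f$ is supported in $I$ and $g$ in $I'$, where $I,I'\in\D$ are disjoint. Then $f^{(m)}$ and $g^{(m)}$ are supported in the disjoint
sets $\Gamma_I$ and $\Gamma_{I'}$. Hence $D(f^{(m)},g^{(m)})=0$, and
\[
  \langle g,Wf\rangle=\lim_mR(f^{(m)},g^{(m)})=\lim_m\langle g^{(m)},Tf^{(m)}\rangle=\langle g,ATBf\rangle .
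\]
Since $X'$ separates points, the operator $M=ATB-W$ satisfies $P_{I'}MP_I=0$. By Lemma~\ref{lem:multiplier} it is a pointwise multiplier.\qed

\section{Pointwise multipliers and factorization of the identity}\label{sec:factor}

\subsection{Measurable factorizations}
We use the Jankov--von Neumann theorem in the following form~\cite[Theorems 18.1 and 21.10]{kechris}. If $\mathcal P$ is a Polish space and
$\mathcal S\subset[0,1)\times\mathcal P$ is Borel, then the projection of $\mathcal S$ onto $[0,1)$ is Lebesgue measurable, and on it there is a
Lebesgue measurable function whose graph lies in $\mathcal S$.

\begin{lem}\label{lem:selection}
  Let $X,Y$ be separable, let $M\colon[0,1)\to\Lin(Y)$ be bounded and strongly Borel, and let $C>0$. Denote by $\Omega_C(M)$ the set of those $t$
  for which there are $U\in\Lin(Y,X)$ and $V\in\Lin(X,Y)$ with
  \[
    \|U\|\le C,\qquad\|V\|\le1,\qquad UM(t)V=\Id_X .
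  \]
  Then $\Omega_C(M)$ is Lebesgue measurable. For each measurable $\Omega\subset\Omega_C(M)$ there are operators
  $U\colon L^p(\Omega;Y)\to L^p(\Omega;X)$ and $V\colon L^p(\Omega;X)\to L^p(\Omega;Y)$ with $\|U\|\le C$, $\|V\|\le1$ and $UMV=\Id$.
\end{lem}

\begin{proof}
  Closed balls of operators between separable spaces are Polish in the strong operator topology, and composition is continuous on them. So the
  admissible triples $(t,U,V)$ form a Borel set. Choose $U(t)$ and $V(t)$ by the Jankov--von Neumann theorem and let them act pointwise.
\end{proof}

Recall that $L^p(\Omega;X)$ is isometric to $L^p(X)$ whenever $|\Omega|>0$. Fix a measure preserving Borel isomorphism
$\theta\colon[0,1)^2\to[0,1)$. For a pointwise multiplier $M$ on $L^p(X)$, let its \emph{section} $M_t$ be the multiplier on $L^p(X)$ with symbol
$s\mapsto M(\theta(t,s))$.

\begin{pro}\label{pro:sections}
  Let $X$ be separable, $Z=L^p(X)$ and $T\in\Lin(Z)$. Suppose that $AB=\Id$ and $ATB=M+W$, where $M$ is a pointwise multiplier and $W$ is
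  compact. Suppose also that, for every $t$, the identity of $X$ factors through $M_t$ or through $\Id-M_t$. Then the identity of $Z$ factors
  through $T$ or through $\Id-T$.
\end{pro}

\begin{proof}
  The map $\theta$ identifies $Z$ with $L^p(Z)$, and $M$ with the multiplier whose symbol is $t\mapsto M_t\in\Lin(Z)$. This symbol is strongly
  Borel, by Fubini's theorem and the separability of $Z$.

  Apply Lemma~\ref{lem:selection}, with $Y=Z$, to the symbols $(M_t)$ and $(\Id-M_t)$. The resulting sets $\Omega_C$, $C\in\N$, together cover
  $[0,1)$. So one of them has positive measure. Since $A(\Id-T)B=(\Id-M)-W$, we may replace $T$ by $\Id-T$ and assume that this set belongs to
  $(M_t)$. The lemma gives $U,V\in\Lin(Z)$ with $UMV=\Id$. Thus
  \[
    UATBV=\Id+K,
  \]
  where $K=UWV$ is compact. We have $\|P_EK\|\to0$ as $|E|\to0$. Hence, for a short interval $E$, the operator $P_E(\Id+K)P_E$ is invertible on
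  $L^p(E;X)$. It follows that the identity of $Z$ factors through $T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pfp}]
  Condition (i) implies (ii) because $X$ is complemented in $L^p(X)$. Condition (ii) implies (i) by Theorem~\ref{thm:reduction} and
  Proposition~\ref{pro:sections}.

  Given a multiplier $M$, put $Sx=\int_0^1M(s)x\,ds$. Then $S$ factors through $M$, and $\Id_X-S$ factors through $\Id-M$. Hence the primary
  factorization property of $X$ implies (ii).
\end{proof}

\subsection{Spaces with an unconditional basis}
After renorming, we assume that the basis $(e_n)$ of $X$ is $1$-unconditional. A pointwise multiplier is \emph{diagonal} if it is multiplication
by a bounded Borel function on $[0,1)\times\N$.

\begin{lem}\label{lem:diagonal}
  For every pointwise multiplier $M$ on $L^p(X)$ there are contractions $A,B$ with $AB=\Id$ such that $AMB$ is a diagonal multiplier.
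\end{lem}

\begin{proof}
  Put $m_{kl}(s)=\langle e_k^*,M(s)e_l\rangle$. By Lyapunov's convexity theorem, every Borel set can be split into two parts on which finitely
  many given integrable functions have equal integrals. We use this to construct a faithful system $(\Gamma_I)$ and Borel functions
  $\rho_n\colon[0,1)\to\{\pm1\}$ such that
  \begin{equation}\label{eq:lyapunov}
    \int_{\Gamma_I}\rho_k\rho_l\,m_{kl}=0,\qquad k\ne l,\ I\in\D .
  \end{equation}
  Suppose that the sets of level $n-1$ and the signs $\rho_1,\dots,\rho_{n-1}$ have been chosen, and that~\eqref{eq:lyapunov} holds for them.
  First choose $\rho_n$ on each $\Gamma_I$, $I\in\D_{n-1}$, so that~\eqref{eq:lyapunov} holds for all distinct $k,l\le n$. Then split each such
  $\Gamma_I$ into two sets of equal measure on which these integrals are equal, and hence zero. This completes the construction. By additivity,
  \eqref{eq:lyapunov} holds at all levels.

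  Let $\Pi$ be multiplication by $(s,n)\mapsto\rho_n(s)$, and define $A,B$ by~\eqref{eq:AB}. By Lemma~\ref{lem:multiplier}, $AMB$ is a pointwise
  multiplier. The integral over $I$ of the $(k,l)$ entry of its symbol is the integral in~\eqref{eq:lyapunov}. So the entries with $k\ne l$
  vanish almost everywhere.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unconditional}]
  The decomposition method shows that (ii) implies (i). Since $L^p(X)=Z_\Lambda\oplus Z_{\Lambda^c}$, condition (i) implies (iii).

  Assume (iii), and let $T\in\Lin(L^p(X))$. By Theorem~\ref{thm:reduction} and Lemma~\ref{lem:diagonal}, there are $A,B$ with $AB=\Id$ and
  $ATB=M+W$, where $M$ is diagonal and $W$ is compact. Fix $t$. The section $M_t$ is multiplication by a bounded Borel function $d$. Put
  $\Lambda=\{d\ge1/2\}$. Then $M_t$ is invertible on $Z_\Lambda$, and $\Id-M_t$ is invertible on $Z_{\Lambda^c}$. By (iii), the identity of $X$
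  factors through one of these two operators. Proposition~\ref{pro:sections} now gives (ii).

  For the last assertions, let $\Lambda$ be given and put
  \[
    a_n=|\{s:(s,n)\in\Lambda\}|,\qquad N=\{n:a_n\ge1/2\}.
  \]
  The operator $x\mapsto\int_0^1\chi_\Lambda\cdot(1\otimes x)$ maps $e_n$ to $a_ne_n$, and it factors through $Z_\Lambda$. It is invertible on
  $X_N$, so $Z_\Lambda$ contains a complemented copy of $X_N$. In the same way, $Z_{\Lambda^c}$ contains a complemented copy of $X_{N^c}$. Thus
  the stated condition on $X$ implies (iii). If $X$ is primary, then $X_N$ or $X_{N^c}$ is isomorphic to $X$, so that condition holds.
\end{proof}

\section{Localization of operators on \texorpdfstring{$L^1(X)$}{L1(X)}}\label{sec:one}

On $L^1(X)$ the off-diagonal parts of an operator are absolutely summable, as in the scalar case~\cite{kalton}. The next lemma makes this
summability uniform over the unit ball of $X$.

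\begin{lem}\label{lem:tails}
  Suppose that $X$ contains no complemented copy of $\ell^1$. If $(q_k)$ are seminorms on $X$ with $\sum_kq_k(x)\le\|x\|$, then
  \[
    \lim_{n\to\infty}\ \sup_{\|x\|\le1}\ \sum_{k\ge n}q_k(x)=0 .
  \]
\end{lem}

\begin{proof}
  Otherwise there are $\varepsilon>0$, disjoint finite sets $F_j\subset\N$ and vectors $x_j$ with $\|x_j\|\le1$ and
  $\sum_{k\in F_j}q_k(x_j)>\varepsilon$. By the Hahn--Banach theorem there are functionals $x_j^*$ with $|x_j^*|\le\sum_{k\in F_j}q_k$ and
  $\|x_j^*\|>\varepsilon$. All finite sums $\sum_j\pm x_j^*$ have norm at most one. By the theorems of Bessaga and Pe{\l}czy\'nski~\cite{bp},
  $X^*$ contains $c_0$, and hence $X$ contains a complemented copy of $\ell^1$.
\end{proof}

\begin{pro}\label{pro:localization}
  Let $X$ be separable and contain no complemented copy of $\ell^1$, and let $T\in\Lin(L^1(X))$. There is a pointwise multiplier $M$ with the
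  following property. For every $\eta>0$, every set of positive measure contains a set $\Omega$ of positive measure such that
  \[
    \|P_\Omega(T-M)P_\Omega\|\le\eta .
  \]
\end{pro}

\begin{proof}
  We may assume that $\|T\|\le1$. Put
  \[
    T_k=\sum_{I\in\D_k}P_ITP_I,\qquad S_k=T_k-T_{k+1},\qquad k\ge0 .
  \]
  Let $I_m(s)$ be the interval in $\D_m$ which contains $s$. For $m>k$ we have
  \[
    S_k(\chi_{I_m(s)}\otimes x)=P_{I_k(s)\setminus I_{k+1}(s)}\,T(\chi_{I_m(s)}\otimes x).
  \]
  The sets on the right are disjoint for different $k$. Hence the seminorms $q_{k,m}(s,x)=2^m\|S_k(\chi_{I_m(s)}\otimes x)\|_1$ satisfy
  $\sum_{k<m}q_{k,m}(s,x)\le\|x\|$.

  For fixed $k$ and $x$, the triangle inequality shows that $(q_{k,m}(\cdot,x))_{m>k}$ is a bounded submartingale. By separability, for $s$
  outside one Borel null set, the limits $q_k(s,x)=\lim_mq_{k,m}(s,x)$ exist for all $k$ and $x$. They are seminorms in $x$, and
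  $\sum_kq_k(s,x)\le\|x\|$.

  For a step function $f$ and large $m$, the triangle inequality gives $\|S_kf\|_1\le\int q_{k,m}(s,f(s))\,ds$. Letting $m\to\infty$ and using
  density, we obtain
  \begin{equation}\label{eq:domination}
    \|S_kf\|_1\le\int_0^1q_k(s,f(s))\,ds,\qquad f\in L^1(X).
  \end{equation}
  Thus $\sum_k\|S_kf\|_1\le\|f\|_1$, and $(T_k)$ converges strongly to an operator $M$. By Lemma~\ref{lem:multiplier}, $M$ is a pointwise
  multiplier.

  The functions
  \[
    \sigma_n(s)=\sup_{\|x\|\le1}\sum_{k\ge n}q_k(s,x)
  \]
  are measurable, by separability. By Lemma~\ref{lem:tails} they tend to zero almost everywhere. So inside any set of positive measure we can
  find a set $\Omega$ of positive measure and an $n$ such that $\sigma_n\le\eta$ on $\Omega$ and $\Omega$ lies in a single interval of $\D_n$.
  Then $P_\Omega TP_\Omega=P_\Omega T_nP_\Omega$. For $f$ supported in $\Omega$, \eqref{eq:domination} gives
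  \[
    \|P_\Omega(T-M)f\|_1\le\sum_{k\ge n}\|S_kf\|_1\le\eta\|f\|_1 .\qedhere
  \]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
  Let $T\in\Lin(L^1(X))$, and let $M$ be given by Proposition~\ref{pro:localization}. We apply Lemma~\ref{lem:selection} with $Y=X$. Since $X$ has
  the primary factorization property, the sets $\Omega_C(M)$ and $\Omega_C(\Id-M)$, $C\in\N$, cover $[0,1)$. Replacing $T$ and $M$ by $\Id-T$ and
  $\Id-M$ if necessary, we may assume that $|\Omega_C(M)|>0$ for some $C$.

  Choose $\Omega\subset\Omega_C(M)$ by Proposition~\ref{pro:localization}, with $\eta=1/(2C)$. Let $U,V$ be the operators given by
  Lemma~\ref{lem:selection}. Then $\|UP_\Omega TV-\Id\|\le1/2$ on $L^1(\Omega;X)$. So $UP_\Omega TV$ is invertible, and the identity of $L^1(X)$
  factors through $T$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{acuaviva} A.~Acuaviva, \emph{Preservation of primariness under $\ell_1$-, $c_0$-, and $\ell_\infty$-sums of Banach spaces},
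  arXiv:2606.26417 (2026).

\bibitem{aa} A.~Acuaviva and P.~Acuaviva, \emph{Mathematical discovery in the wild: AI-guided proofs in Banach space theory},
  arXiv:2607.17388 (2026).

\bibitem{ak} A.~Acuaviva and T.~Kania, \emph{Primariness and the primary factorisation property}, arXiv:2605.21711 (2026).

\bibitem{bp} C.~Bessaga and A.~Pe{\l}czy\'nski, \emph{On bases and unconditional convergence of series in Banach spaces}, Studia Math.
  \textbf{17} (1958), 151--164.

\bibitem{capon82} M.~Capon, \emph{Primarit\'e de $L^p(L^r)$, $1<p,r<\infty$}, Israel J. Math. \textbf{42} (1982), 87--98.

\bibitem{capon83} M.~Capon, \emph{Primarit\'e de $L^p(X)$}, Trans. Amer. Math. Soc. \textbf{276} (1983), 431--487.

\bibitem{cw} R.~R. Coifman and G.~Weiss, \emph{Transference methods in analysis}, CBMS Regional Conference Series in Mathematics 31,
  American Mathematical Society, 1977.

\bibitem{kalton} N.~J. Kalton, \emph{The endomorphisms of $L_p$ $(0\le p\le1)$}, Indiana Univ. Math. J. \textbf{27} (1978), 353--381.

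\bibitem{kechris} A.~S. Kechris, \emph{Classical descriptive set theory}, Graduate Texts in Mathematics 156, Springer, 1995.

\bibitem{laustsen} N.~J. Laustsen, \emph{Maximal ideals in the algebra of operators on certain Banach spaces}, Proc. Edinb. Math. Soc.
  \textbf{45} (2002), 523--546.

\bibitem{lmms22} R.~Lechner, P.~Motakis, P.~F.~X. M\"uller and Th.~Schlumprecht, \emph{The space $L_1(L_p)$ is primary for $1<p<\infty$},
  Forum Math. Sigma \textbf{10} (2022), e32.

\bibitem{lmms23} R.~Lechner, P.~Motakis, P.~F.~X. M\"uller and Th.~Schlumprecht, \emph{Multipliers on bi-parameter Haar system Hardy spaces},
  arXiv:2310.13089 (2023).

\bibitem{ls} R.~Lechner and T.~Speckhofer, \emph{Factorization in Haar system Hardy spaces}, preprint (2023).

\bibitem{lindenstrauss} J.~Lindenstrauss, \emph{Decomposition of Banach spaces}, Indiana Univ. Math. J. \textbf{20} (1971), 917--919.

\bibitem{lp} J.~Lindenstrauss and A.~Pe{\l}czy\'nski, \emph{Contributions to the theory of the classical Banach spaces}, J. Funct. Anal.
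  \textbf{8} (1971), 225--249.

\bibitem{maurey} B.~Maurey, \emph{Sous-espaces compl\'ement\'es de $L^p$, d'apr\`es P.~Enflo}, S\'eminaire Maurey--Schwartz 1974--1975,
  Expos\'e III.

\bibitem{pelczynski} A.~Pe{\l}czy\'nski, \emph{Projections in certain Banach spaces}, Studia Math. \textbf{19} (1960), 209--228.

\bibitem{steele} J.~M. Steele, \emph{An Efron--Stein inequality for nonsymmetric statistics}, Ann. Statist. \textbf{14} (1986), 753--758.

\end{thebibliography}

\end{document}
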